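\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\hL}{\hat L}
\newcommand{\hE}{\hat E}

\begin{document}

\title[Finite presentability of Johnson filtrations]{Finite presentability of the Johnson filtration for free metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_n$ be the free metabelian group of rank $n$. We prove that for large $n$ the group $IA(M_n)$ is finitely presented, and so is each of its subgroups that contains a term of its lower central series. This includes every term of the Andreadakis--Johnson filtration. The bound on $n$ does not depend on the term.
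\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be the free metabelian group of rank $n$, and let $IA(M_n)$ be the group of its automorphisms that act trivially on the abelianization. We prove that for $n\ge 10^4$ every subgroup of $IA(M_n)$ containing a term $\gamma_kIA(M_n)$ of the lower central series is finitely presented. This applies to $IA(M_n)$ itself and to all the kernels of the maps $Aut(M_n)\to Aut(M_n/\gamma_kM_n)$, $k\ge2$, which form the Andreadakis--Johnson filtration. One bound on $n$ serves for all $k$. We have not tried to lower it, and the argument says nothing about small ranks.

Bachmuth and Mochizuki showed that $Aut(M_3)$ is not finitely generated \cite{BM1}. For $n\ge4$ they and Roman'kov showed that every automorphism of $M_n$ lifts to the free group $F_n$ \cite{BM2,Ro}, so $IA(M_n)$ is finitely generated. Problem (M2) of \cite{BMS} asks whether $Aut(M_n)$ is finitely presented for $n\ge4$. Finite presentability passes up from $IA(M_n)$ to $Aut(M_n)$, but it does not in general pass down to normal subgroups of infinite index, and these are our concern. We know of no earlier proof of finite presentability for any of the subgroups above. For comparison, Church, Ershov and Putman \cite{CEP}, extending work of Ershov and He \cite{EH}, proved that $\gamma_kIA(F_n)$ is finitely generated once $n$ exceeds a bound that grows linearly with $k$.

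The group $IA(M_n)$ consists of $n\times n$ matrices over a ring of dimension $n+1$, so it lies outside the usual stable range. We rely on the theorems of Suslin \cite{Su} and Tulenbaev \cite{Tu}, which give stability for $K_1$ and $K_2$ independently of the number of variables. Several of our methods also have earlier models. The induction in Section 4 adapts those of Rehmann--Soul\'e \cite{RS} and Krsti\'c--McCool \cite{KM}. Canonical lifts of transvections are due to van der Kallen \cite{vdK2}, and working with high powers of an ideal is in the spirit of the pro-group method used in \cite{LSV}. Removing the variables one at a time is the strategy of \cite{BM2}.

\section{Tools and outline of proof}

Let $R=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, with augmentation ideal $I$. Let $V=R^n$, with basis $e_1,\dots,e_n$, and define $\sigma\in V^*$ by $\sigma(e_i)=x_i-1$. Bachmuth \cite{Ba} identified $IA(M_n)$ with
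$$G=\{\gamma\in GL(V)\mid \sigma\gamma=\sigma\}.$$
Write $\iota_v$ for contraction with a covector $v$, and $\partial=\iota_\sigma$ for the Koszul differential on $\Lambda^*V$. For $J\subset\{1,\dots,n\}$ let $V_J$ be the corresponding coordinate summand, and put $\Omega=\ker\sigma$ and $\Omega_J=\Omega\cap V_J$. Since $R$ is a localization of the polynomial ring on the $x_i-1$, exactness of the graded Koszul complex gives
\begin{equation}\label{koszul}
\Omega_J=\partial\Lambda^2V_J,\qquad \ker\partial\cap I^{c+1}\Lambda^2V_J=I^c\,\partial\Lambda^3V_J .
\end{equation}
In particular $\Omega\subset IV$, so all elements of $G$ are congruent to $1$ modulo $I$.

A finitely generated $R$--module will be called \emph{thin} if it vanishes on inverting any one of the $x_i-1$. It is then killed by a power of $I$, so it is a finitely generated abelian group. Our thin modules will mostly come from the fact that inverting $x_i-1$ makes the Koszul complex split exact.

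For $u\in\Omega$ and $v\in V^*$ with $v(u)=0$ there is a \emph{transvection} $t(u,v)=1+uv\in G$, and $\gamma\,t(u,v)\gamma^{-1}=t(\gamma u,v\gamma^{-1})$. Commutators are $[a,b]=aba^{-1}b^{-1}$. If $a$ commutes with $c$, and $[b,c]$ commutes with both $c$ and $[a,b]$, then expanding $a[b,c]a^{-1}=[\,[a,b]b,c\,]$ gives
\begin{equation}\label{assoc}
[a,[b,c]]=[[a,b],c].
\end{equation}

We need the following facts about the Steinberg groups $\St_m(S)$ of a commutative ring $S$, where $m\ge5$.

\begin{enumerate}
\item[(S1)] The kernel $K_2(m,S)$ of $\St_m(S)\to GL_m(S)$ is central \cite{vdK2}. If $S$ is a finitely generated ring, then $\St_m(S)$ is finitely presented \cite{RS,KM}.

\item[(S2)] For an ideal $\fj$, the relative group $\St_m(S,\fj)$ is the group with $\St_m(S)$--action generated by symbols $\mathsf y_{ab}(\alpha)$, $a\ne b$, additive in $\alpha\in\fj$, subject to
\begin{align*}
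\mathsf x_{cd}(r)\cdot\mathsf y_{ab}(\alpha)&=\mathsf y_{ab}(\alpha) &&(d\ne a,\ c\ne b),\\
\mathsf x_{ca}(r)\cdot\mathsf y_{ab}(\alpha)&=\mathsf y_{cb}(r\alpha)\,\mathsf y_{ab}(\alpha) &&(c\ne b),\\
\mathsf x_{bd}(r)\cdot\mathsf y_{ab}(\alpha)&=\mathsf y_{ad}(-r\alpha)\,\mathsf y_{ab}(\alpha) &&(d\ne a),
\end{align*}
and to the condition that $\mathsf x_{ab}(\alpha)$ acts as conjugation by $\mathsf y_{ab}(\alpha)$. The kernel of $\St_m(S,\fj)\to\St_m(S)$ is the relative homology group $H_3(\St_m(S/\fj),\St_m(S))$. See \cite{Ke,Lo}, and \cite[Section 2.3]{LS} for finite $m$. The image of $\St_m(S,\fj)$ in $GL_m(S)$ is denoted $E_m(S,\fj)$.

\item[(S3)] If $S$ is a Laurent polynomial ring over $\Z$, then $SL_m(S)$ is generated by elementary matrices and is transitive on unimodular rows \cite{Su}.

\item[(S4)] Let $S$ be a domain. If $p\in S[x]$ is monic, then $K_2(m,S[x])$ injects into $K_2(m,S[x]_p)$. If $a,b\in S$ generate the unit ideal, then the kernel of $K_2(m,S)\to K_2(m,S_b)$ maps onto the kernel of $K_2(m,S_a)\to K_2(m,S_{ab})$. See \cite[Corollary 5.2, Proposition 1.4]{Tu} and \cite{LSV}.
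\end{enumerate}

\begin{lemma}\label{K2}
If $S$ is a Laurent polynomial ring over $\Z$ in finitely many variables, then $K_2(m,S)$ is finitely generated.
\end{lemma}

\begin{proof}
This is a standard use of (S4); see also \cite{Bh} for stability over Laurent rings. Call a polynomial special if it is monic with constant term $1$. For a domain $B$, the two parts of (S4) show that $K_2(m,B[x^{\pm1}])$ maps injectively when special polynomials are inverted.

If $D$ is a Noetherian domain of dimension at most one, so is the localization of $D[x^{\pm1}]$ at the special polynomials. Indeed, a prime of height two lies over a maximal ideal of $D$, and over a field every polynomial with nonzero constant term divides a special one. Treating the variables in turn, we embed $K_2(m,S)$ in $K_2(m,D)$ for a localization $D$ of $S$ of dimension at most one. For such a ring $K_2(m,D)$ injects into $K_2(D)$ \cite{vdK1}. Hence $K_2(m,S)$ injects into $K_2(S)$, which is finitely generated by the fundamental theorem of $K$--theory.
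\end{proof}

\begin{lemma}\label{nil}
Let $S$ be a finitely generated ring and $\mathfrak n$ a nilpotent ideal whose additive group is finitely generated. Then the kernel $K$ of $\St_m(S)\to\St_m(S/\mathfrak n)$ is polycyclic.
\end{lemma}

\begin{proof}
Let $C=K\cap K_2(m,S)$. Then $K/C$ lies in the finitely generated nilpotent group $1+M_m(\mathfrak n)$, so $\St_m(S)/C$ is finitely presented by (S1). Since $\St_m(S)$ is finitely generated, $C$ is the normal closure of a finite set. Being central, it is finitely generated.
\end{proof}

Here is the plan. For each $c\ge1$ we define a subgroup $L=L_c$ of $G$, generated by certain elementary transvections with coefficients in $I^c$. In Section 4 we lift these to a finitely presented group $\hL$ mapping onto $L$. In Sections 5 and 6 we extend the lifts to a family of transvections that is invariant under conjugation, at the price of a higher power of $I$. This gives a normal subgroup $\hE$ of $\hL$, with image $E$ normal in $G$. Section 7 shows that the kernel of $\hE\to E$ is polycyclic, and Section 8 that $G/E$ is polycyclic. It follows that $L$ is finitely presented, and the theorem is deduced by letting $c$ grow.

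\section{Vectors in general position}

Multiplying the coefficient of a transvection by $\sigma(f)$ will amount to taking a commutator with a second transvection built from the vector $f$. For this we need a finite supply of vectors $f$ that are independent of whatever else is in use.

\begin{lemma}\label{vectors}
For $n\ge10^4$ there are disjoint finite sets $\cG_1,\dots,\cG_{14}\subset\{0,1\}^n$, each spanning $\Z^n$, such that each of their vectors has support of size between $49$ and $n/50$, and any two of these supports have at most $3$ points in common.
\end{lemma}

\begin{proof}
Choose a prime $q$ with $\sqrt n\le q\le2\sqrt n\le n/50$. Identify $\{1,\dots,n\}$ with a subset of $\mathbb F_q^2$ containing $50$ vertical lines. Assign distinct polynomials of degree at most $3$ without constant term to the pairs $(l,i)$ with $1\le l\le14$ and $0\le i\le n$. This is possible since $14(n+1)\le q^3$.

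The $q$ vertical translates of the graph of the polynomial for $(l,i)$ partition $\{1,\dots,n\}$. Remove the point $i$ if $i>0$, and put the indicator vectors of the parts into $\cG_l$. Their sum is $(1,\dots,1)$ if $i=0$ and $(1,\dots,1)-e_i$ otherwise, so $\cG_l$ spans. Distinct graphs meet in at most three points.
\end{proof}

Let $\cV$ be the union of the $\cG_l$ and the standard basis. Among any $17$ elements of $\cV$, each nonstandard one has a coordinate where it is $1$ and the others are $0$. So any $17$ elements of $\cV$ are part of a basis of $\Z^n$. Also, the $\sigma(f)$ with $f\in\cG_l$ generate $I$, for each $l$.

\section{Elementary transvections}

A \emph{pair} is $A=(p,p')$ with $p\ne p'$ in $\cV$. Put
$$k_A=\partial(p\wedge p')=\sigma(p)p'-\sigma(p')p,$$
abbreviated to $k_{ab}$ when $A=(e_a,e_b)$. For a set $X$ of integer vectors, $X^\perp$ is the group of integer covectors vanishing on $X$. We use the same notation for a set of coordinates. Fix $c\ge1$ and let $L=L_c$ be the subgroup of $G$ generated by all $t(k_A,w)$ with $w\in I^cA^\perp$.

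\begin{proposition}\label{elem}
There are a finitely presented group $\hL$ mapping onto $L$ and homomorphisms $T_A\colon I^cA^\perp\to\hL$, whose images generate $\hL$, such that $T_A(w)$ lifts $t(k_A,w)$ and the following hold.
\begin{enumerate}
\item[(R1)] $[T_A(w),T_{A'}(w')]=T_A(w(k_{A'})w')$ whenever $w'$ vanishes on $A\cup A'$.
\item[(R2)] Let $J$ be the union of the supports of at most three elements of $\cV$. If the pairs $A_i$ are supported in $J$ and $\sum r_ik_{A_i}=0$ with $r_i\in R$, then $\prod T_{A_i}(r_iw)=1$ for all $w\in I^cJ^\perp$.
\end{enumerate}
\end{proposition}

Relation (R1) says that $T_{A'}(w')$ acts \emph{correctly} on $T_A$, that is, by the conjugation formula that holds in $G$. By convention, reversing the pair $A$ inverts $T_A$.

\begin{proof}
Each of $(x_i-1)^{c+14}$ and $(x_i^{-1}-1)^{c+14}$ is a finite sum of elements
$$\beta=\rho\,\sigma(f_1)\cdots\sigma(f_{14}),\qquad \rho\in I^c,\quad f_l\in\cG_l .$$
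Fix such expressions and let $P$ be the polynomial ring over $\Z$ with one variable for each $\beta$ that occurs. Then $R$ is a finitely generated $P$--module, so $I^c$ is a finitely presented one. Choose a finite generating set $\cM$ of it that contains all the elements $\beta/\sigma(f_l)$. Let $N$ be the additive group generated by the elements
$$\lambda,\qquad\lambda\lambda'\sigma(f),\qquad\lambda\lambda'\lambda''\sigma(f)\sigma(f')
\qquad(\lambda,\lambda',\lambda''\in\cM,\ f,f'\in\cV).$$
We first define $T_A(\xi w)$ for $w\in A^\perp$ and formal coefficients $\xi\in P\otimes_\Z N$. A \emph{monomial} is the product of a monomial of $P$ and an element of a fixed basis of $N$.

A \emph{link} is a triple $\kappa=(f,y,\lambda)$ where $(f,y)$ is a pair and $\lambda\in N$. Its value is $|\kappa|=\lambda\sigma(f)$, and $r\kappa$ denotes $(f,y,r\lambda)$. It is a \emph{$\beta$--link} if $f$ is one of the fourteen vectors of $\beta$, $y$ is standard, and $\lambda=\beta/\sigma(f)$. If $y\notin A$, put
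$$(\xi*\kappa)(w)=[\,T_A(\xi w_y),\,T_{(f,y)}(\lambda w)\,],\qquad w\in(A\cup\{f,y\})^\perp,$$
where $w_y\in(A\cup\{f\})^\perp$ has $w_y(y)=1$. This lifts $t(k_A,|\kappa|\xi w)$. We want:
\begin{enumerate}
\item[(a)] $T_A(\xi w)$ and $T_{A'}(\xi'w')$ commute if $w,w'\in(A\cup A')^\perp$.
\item[(b)] $T_A(\beta\xi w)=(\xi*\kappa)(w)$ for every $\beta$--link $\kappa$ disjoint from $A$.
\end{enumerate}
By (a), the choice of $w_y$ will not matter.

Begin with the free product of the finitely generated abelian groups of symbols $T_A(\xi w)$ with $\xi$ of degree at most $2$. Impose (a) and (b) in this range. Also impose (R1) in degree $0$ when the first coefficient is $\lambda$ and the second is $\lambda'$ or $\lambda'\lambda''\sigma(f)$, with $\lambda,\lambda',\lambda''\in\cM$. By additivity, finitely many relations suffice. Call the result $\hL$. We will later add finitely many more relations that hold in $G$, without changing the name.

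In each argument below at most $14$ elements of $\cV$ are in use. We extend them to a basis of $\Z^n$, and by additivity we may take all covectors from the dual basis. A dual basis covector is nonzero on at most one of several disjoint links. So, by including two or three disjoint $\beta$--links among the vectors in use, we can always find an auxiliary $\beta$--link on which the given covectors vanish.

Let $\kappa=(f,y,\lambda)$ and $\kappa'=(f',y',\lambda')$ be disjoint links, with coefficients for which (R1) has been imposed. Apply \eqref{assoc} to $T_A(\xi w_y)$, $T_{(f,y)}(\lambda w_{y'})$ and $T_{(f',y')}(\lambda'w)$. Its hypotheses follow from (a), and it gives
\begin{equation}\label{link}
(\xi*\kappa)(w_{y'})=T_A(\xi'w_{y'})\quad\Longrightarrow\quad(\xi'*\kappa')(w)=(\xi*|\kappa'|\kappa)(w).
\end{equation}
In this situation we write $(\xi*\kappa)*\kappa'$ for $\xi'*\kappa'$. Suppose that $\lambda,\lambda'\in\cM$ and that $\xi=\beta_0\xi_0$ is a monomial of positive degree. Then
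\begin{equation}\label{swap}
((\xi*\kappa)*\kappa')(w)=((\xi*\kappa')*\kappa)(w)
\end{equation}
whenever both sides are defined. Indeed, if $\kappa_0$ is an auxiliary $\beta_0$--link, two applications of \eqref{link} turn either side into $(\xi_0*|\kappa||\kappa'|\kappa_0)(w)$.

\smallskip
\emph{The induction on degree.} Assume that the $T_A$ are defined and satisfy (a) and (b) through degree $d\ge2$, and let $\mu$ be a monomial of degree $d+1$. For each $\beta$ dividing $\mu$ and each $\beta$--link $\kappa=(f,y,\lambda)$ disjoint from $A$, consider the function $\phi_\kappa=(\mu/\beta)*\kappa$ on $(A\cup\{f,y\})^\perp$. Write $\mu/\beta=\beta_0\xi_0$. For an auxiliary $\beta_0$--link $\kappa_0$, formula \eqref{link} gives
$$\phi_\kappa(w)=(\xi_0*\beta\kappa_0)(w).$$
If $w$ and $w'$ both vanish on $\kappa_0$, the right side commutes with $T_{(f,y)}(\lambda w')$ by (a). Therefore $\phi_\kappa$ is a homomorphism. The formula also shows that the $\phi_\kappa$ for two links with the same $\beta$ agree on their common domain. For links belonging to different variables $\beta,\beta'$ we may thus assume that the links are disjoint, and agreement follows from \eqref{swap} with $\xi=\mu/\beta\beta'$.

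Take three disjoint links. Any two dual basis covectors in $A^\perp$ lie in the domain of one of the three $\phi_\kappa$, so these extend to a single homomorphism $w\mapsto T_A(\mu w)$ on $A^\perp$. Using a basis that also contains a fourth link, we see that it extends every $\phi_\kappa$. This gives (b) in degree $d+1$.

For (a), use an auxiliary link, with $w_y$ vanishing on $A'$, to write $T_A(\mu w)$ as a commutator of two elements of lower degree. Both commute with $T_{A'}(\xi'w')$, by induction on the sum of the degrees. This completes the induction.

\smallskip
\emph{Linear relations.} The group $A^\perp$ is spanned by the covectors vanishing on one or the other of two disjoint links. So by (b), the $\xi$ with $T_A(\xi w)=1$ for all $w$ form a $P$--submodule. The kernel of $P\otimes N\to I^c$ is finitely generated, so finitely many further relations make $T_A$ a homomorphism on $I^cA^\perp$.

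The same argument applies to (R2). Using links that avoid $J$ and the three vectors defining it, we see that the tuples $(\rho_i)$ with $\prod T_{A_i}(\rho_iw)=1$ for all $w\in J^\perp$ form a $P$--module. The tuples required by (R2) span a finitely generated $P$--module, so again finitely many relations suffice.

\smallskip
\emph{Commutator relations.} Let $\kappa=(f,y,\lambda)$ be any link with $\lambda\in\cM$ and $y\notin A$. We claim that $(\xi*\kappa)(w)=T_A(|\kappa|\xi w)$ for all monomials $\xi$. Impose this in degrees $0$ and $1$. If it holds for a monomial $\xi$ of positive degree and $\kappa'$ is an auxiliary $\beta$--link, then (b) and \eqref{swap} give
$$(\beta\xi*\kappa)(w)=((\xi*\kappa)*\kappa')(w)=T_A(\beta|\kappa|\xi w),$$
which proves the claim.

Now $A^\perp$ is spanned by $(A\cup A')^\perp$ and the $w_y$ for $y\in A'-A$. So the claim and (a) show that $T_{A'}(\lambda w')$ acts correctly on $T_A$ for $\lambda\in\cM$ and $w'\in(A\cup A')^\perp$. The set of all $\lambda\in I^c$ with this property, for all $A'$ and $w'$, is an additive group. By (b) it is closed under multiplication by each $\beta$. Hence it is $I^c$, and (R1) holds.
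\end{proof}

\section{Transvections with small support}

Put $\fc=I^{c+1}$. For $u=\sum\rho_{ab}k_{ab}\in\fc\,\Omega_J$ with $\rho_{ab}\in\fc$, and $w\in RJ^\perp$, set
$$T(u,w)=\prod T_{(e_a,e_b)}(\rho_{ab}w).$$
By \eqref{koszul}, (R1) and (R2), this is well defined and biadditive, and $T(\rho k_A,w)=T_A(\rho w)$ when $A$ is supported in $J$. If $B$ is a pair and $w'$ vanishes on $V_J$ and on $B$, then (R1) gives
\begin{equation}\label{st}
[T(u,w),T_B(w')]=T(u,w(k_B)w'),\qquad [T_B(v),T(u,w')]=T_B(v(u)w')
\end{equation}
whenever the terms are defined.

We now allow the covector to be nonzero on the support of $u$. Call $\cG_l$ \emph{admissible} for $J$ if each of its vectors has at most $40$ points of its support in $J$. Call $J$ \emph{small} if at least three of the $\cG_l$ are admissible. For example, the union of $20$ points and the support of a pair is small.

\begin{proposition}\label{local}
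There is a power $\fa\subset\fc$ of $I$ and there are lifts $X(\rho;u,v)\in\hL$ of $t(\rho u,v)$, defined for $\rho\in\fa$, $u\in\Omega$ with small support, and $v\in V^*$ with $v(u)=0$, with the following properties.
\begin{enumerate}
\item $X$ is additive in $\rho$, in $v$, and in $u\in\Omega_J$ for small $J$. Scalars from $R$ may be moved among the three arguments.
\item $X(\rho;k_A,w)=T_A(\rho w)$ if $w$ vanishes on $A$.
\item If $A$ and $u$ are supported in one small set, an element $T_A(w)$ with image $\gamma$ conjugates $X(\rho;u,v)$ to $X(\rho;\gamma u,v\gamma^{-1})$.
\item Let $\fb$ be an ideal and $J$ small. Modulo the normal closure of all the groups $T_A(\fa\fb A^\perp)$, the element $X(\rho;u,v)$ with $u\in\Omega_J$ depends on $u$ only modulo $\fa\fb\,\Omega_J$ and on $v$ only modulo $\fa\fb V^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J$ be small, and let $\cG\ne\cG'$ be admissible. Take $f\in\cG$, $f'\in\cG'$ and distinct coordinates $y,y'\notin J$, and put $B=(f,e_y)$ and $B'=(f',e_{y'})$. These four vectors and the basis of $V_J$ are part of a basis of $\Z^n$. Let $w_y,w_{y'}$ be the covectors dual to $e_y,e_{y'}$.

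For $u\in\fc\,\Omega_J$ and $v\in\fc V^*$ with $v(u)=0$, choose $\tilde v\in\fc V^*$ that agrees with $v$ on $V_J$ and vanishes on $B$, and put
$$b_f(u,v)=[\,T(u,w_y),T_B(\tilde v)\,]\;T(\sigma(f)u,\,v-\tilde v).$$
This lifts $t(\sigma(f)u,v)$. By \eqref{st} it does not change if $w_y$ or $\tilde v$ is altered by a covector vanishing on $V_J$ and $B$. So we may assume that $\tilde v$ vanishes on $B'$ too. For $r\in\fc$, apply \eqref{assoc} to $T(u,w_y)$, $T_B(rw_{y'})$ and $T_{B'}(\tilde v)$. The hypotheses hold by \eqref{st} and (R1), and we get
\begin{equation}\label{two}
b_f(u,\,r\sigma(f')v)=b_{f'}(r\sigma(f)u,\,v).
\end{equation}
Call this element $b_{ff'}(u,r,v)$. Comparing the two sides shows that it is independent of $y$ and $y'$, and that scalars can be moved among $u$, $r$ and $v$.

The two expressions, together with \eqref{st} and (R1), give three commutation rules.
\begin{itemize}
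\item The element \eqref{two} commutes with $T(u_1,w)$ if $v(u_1)=0$. To see this, write $w\in RJ^\perp$ as the sum of a covector vanishing on $B$ and one vanishing on $B'$, and use the left side for the first and the right side for the second.
\item Its commutator factor commutes with $T_B(\tilde v_1)$ if $v_1(u)=0$ and $\tilde v_1$ vanishes on $B\cup B'$. Here use the right side.
\item It commutes with $b_{hh'}(u_1,r_1,v_1)$ for $h\in\cG$ and $h'\in\cG'$, if $v(u_1)=v_1(u)=0$. Express the first element by $b_f$ and the second by $b_{h'}$. The entries of one commutator then commute with those of the other, and the first rule deals with the remaining factors.
\end{itemize}
Expand the commutator of a product using the first two rules. This shows that $b_f(u,\cdot)$ is additive on sums of covectors $r\sigma(f')v$ as in \eqref{two}, and that $b_{f'}(\cdot,v)$ is additive on sums of vectors $r\sigma(f)u$.

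Now take any $u\in\Omega_J$ and $v\in V^*$ with $v(u)=0$. By the above, the formula
$$\rho_1\otimes f\otimes r\otimes f'\otimes\rho_2\ \longmapsto\ b_{ff'}(\rho_1u,\,r,\,\rho_2v)$$
defines a homomorphism $\fc\otimes R^{\cG}\otimes\fc\otimes R^{\cG'}\otimes\fc\to\hL$, with tensor products over $R$. The left side of \eqref{two} shows that it factors through the map $R^{\cG'}\to I$, $f'\mapsto\sigma(f')$, and is then independent of $\cG'$. The right side shows the same for $\cG$. So we have a homomorphism on
$$W=\fc\otimes I\otimes\fc\otimes I\otimes\fc$$
that is independent of the admissible families. It is also independent of $J$, since choices made for $J$ are valid for the support of $u$.

The multiplication map $W\to R$ has thin kernel, so by the Artin--Rees lemma it is injective on $I^kW$ for some $k$. Identify $I^kW$ with its image $\fa$, and let $X(\rho;u,v)$ be the value of the homomorphism at $\rho\in\fa$. We have already proved (1). Property (2) follows from (R1), and (4) from the formula for $b_f$, with $\tilde v$ chosen by a fixed linear projection.

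For (3), let $J$ contain both supports. If $w$ vanishes on $B$, then $T_A(w)$ acts correctly on $T_B(\tilde v)$ by (R1), and on the elements $T(\cdot,\cdot)$ by the second formula in \eqref{st}. So it conjugates $b_f(u,v)$ to $b_f(\gamma u,v\gamma^{-1})$. A general $w$ is the sum of a covector vanishing on $A\cup B$ and one vanishing on $A\cup B'$, so (3) follows from \eqref{two}.
\end{proof}

\section{Transvections with unimodular covector}

Let $v\in V^*$ be unimodular. The complex $(\Lambda^*V,\iota_v)$ is then split exact, and $\Lambda^2\ker v=\iota_v\Lambda^3V$. Write $e_J$ for the standard basis elements of $\Lambda^*V$. For $\eta\in\fa\Lambda^2\ker v$, choose $\rho_J\in\fa$ with $\eta=\sum_{|J|=3}\rho_J\,\iota_ve_J$ and define
$$X(\eta,v)=\prod_JX(\rho_J;\,\partial\iota_ve_J,\,v).$$
Any two factors commute, by additivity on a set of six coordinates. The $\rho_J$ are unique up to an element of $\fa\,\iota_v\Lambda^4V$, and this contributes nothing, by additivity on four coordinates. So $X(\eta,v)$ is a well defined lift of $t(\partial\eta,v)$.

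\begin{proposition}\label{global}
The elements $X(\eta,v)$ have the following properties.
\begin{enumerate}
\item They are additive in $\eta$.
\item An element of $\hL$ with image $\gamma$ conjugates $X(\eta,v)$ to $X(\gamma\eta,v\gamma^{-1})$.
\item If $v,v'$ are part of a basis of $V^*$ and $\eta\in\fa\Lambda^2(\ker v\cap\ker v')$, then $X(\eta,v+rv')=X(\eta,v)X(r\eta,v')$.
\item If $\eta\in\Lambda^2\ker v$ is supported in a small set containing a coordinate $y$ with $v(e_y)$ a unit, then $X(\rho\eta,v)=X(\rho;\partial\eta,v)$ for $\rho\in\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is clear. If $\xi\in\Lambda^3V$ has small support, additivity gives $X(\rho\,\iota_v\xi,v)=X(\rho;\partial\iota_v\xi,v)$. Taking $\xi=v(e_y)^{-1}e_y\wedge\eta$ gives (4). For (2) it suffices to consider a generator $T_A(w)$. Apply Proposition \ref{local}(3) to each factor and take $\xi=\gamma e_J$, which is supported in the union of $J$ and the support of $A$.

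In (3), the elements on the right commute with one another as $\eta$ varies, by (2). So both sides are additive in $\eta$, and we may assume $\eta=\rho\,\iota_v\iota_{v'}e_J$ with $|J|=4$. All three elements then come from trivectors supported in $J$, and the statement is additivity in the covector.
\end{proof}

For an ideal $\fb$ let $\hE(\fb)$ be the subgroup generated by the $X(\eta,v)$ with $\eta\in\fa\fb\Lambda^2\ker v$. It is normal in $\hL$. It contains $T_A(\fa\fb A^\perp)$, by (4) and Proposition \ref{local}(2), since $A^\perp$ is spanned by covectors having a coordinate equal to $1$. Proposition \ref{local}(4) therefore gives:

\begin{corollary}\label{cong}
Modulo $\hE(\fb)$, the element $X(\rho\,\iota_v\xi,v)$ depends only on the classes of $\rho\in\fa$, $\xi\in\Lambda^3V$ and $v$ modulo $\fa\fb$.
\end{corollary}

We also need the covector $\sigma$, which is not unimodular. Let $\Delta$ be the subgroup generated by the $X(\rho;k_{ab},\sigma)$. By Proposition \ref{local} it is normal in $\hL$ and is a quotient of $\fa\Lambda^2V/\fa\,\partial\Lambda^3V$. The map $\partial$ from this module to $\Omega$ has thin kernel, so the kernel of $\Delta\to G$ is finitely generated abelian.

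Put $\hE=\hE(I)\Delta$. Its image $E$ is normal in $G$, being generated by the $t(\partial\eta,v)$ with $\eta\in\fa I\Lambda^2\ker v$ and the $t(\omega,\sigma)$ with $\omega\in\fa\Omega$.

\section{The kernel}

We change coordinates in $R$. Put $h_1=x_1\cdots x_6$ and $h_j=h_1x_j$ for $j>1$, so that $R=\Z[h_1^{\pm1},\dots,h_n^{\pm1}]$. Let $s_j=h_j-1$ and $\fb_j=(s_1,\dots,s_j)$. Thus $\fb_0=0$ and $\fb_n=I$. The vectors
$$g_1=e_1+x_1e_2+\dots+x_1\cdots x_5\,e_6,\qquad g_j=g_1+h_1e_j\quad(j>1)$$
satisfy $\sigma(g_j)=s_j$. Each has at most seven nonzero coordinates, at least five of which are units.

Fix $j$ and write $s=s_j$, $g=g_j$, $\fb=\fb_{j-1}$, $\fb'=\fb_j$ and $m=n-1$. Choose a basis $\varepsilon_1,\dots,\varepsilon_m$ of $V/Rg$. For a unimodular covector $v$ on $V/Rg$ and $u\in\fa(V/Rg)$ with $v(u)=0$, put
$$Y(u,v)=X(g\wedge u,v).$$
Its image in $G$ fixes $g$ and acts on $V/Rg$ as $1+suv$. Let $\Sigma$ be the subgroup of $\hL/\hE(\fb)\Delta$ generated by these elements. By Proposition \ref{global}(2), it is normalized by every element of $\hL$ whose image fixes $g$.

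Let $Z\subset\hL$ be the preimage of $\{t(\omega,\sigma)\mid\omega\in\Omega\}$. It contains $\Delta$ and the kernel of $\hL\to L$.

\begin{lemma}\label{sigma}
The intersection of $\Sigma$ with the image of $Z$ is polycyclic.
\end{lemma}

\begin{proof}
Let $S=R/\fa\fb I$ and let $\fj$ be the image of $s\fa$ in $S$. Define $\St_m(S,\fj)\to\Sigma$ by
$$\gamma\cdot\mathsf y_{ab}(s\rho)\ \longmapsto\ Y(\rho\,\gamma\varepsilon_a,\ \varepsilon_b^*\gamma^{-1}),$$
where $\gamma$ is lifted to $\St_m(R)$ and $\rho$ to $\fa$. All the ideals here are generated by monomials in the $s_i$, so $sR\cap\fa\fb I=s\fa\fb$. Thus $\rho$ and the matrix of $\gamma$ are determined modulo $\fa\fb$, and by Corollary \ref{cong} the lifts do not matter. The relations in (S2) hold by parts (1), (2) and (3) of Proposition \ref{global}. The map is onto by (S3).

Suppose that a product of elements $Y(u,v)$ lies in $Z\hE(\fb)$. Its matrix is congruent to some $t(\omega,\sigma)$ modulo $\fb$. It fixes $g$, so $s\omega\equiv0$, hence $\omega\equiv0$ and the matrix is $1$ modulo $\fb$. It is therefore enough to show that each map in the sequence
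$$\St_m(S,\fj)\to\St_m(S)\to\St_m(R/\fb)\to GL_m(R/\fb)$$
has polycyclic kernel. For the last two maps, use Lemmas \ref{nil} and \ref{K2}.

The first kernel is $H_3(\St_m(S/\fj),\St_m(S))$. Since $H_2(\St_m(S))$ is finitely generated, we need only consider the cokernel on $H_3$. The surjection $S/\fj\to R/\fb'$ has thin nilpotent kernel, and it has a section that lifts to $S$. By Lemma \ref{nil},
$$\St_m(S/\fj)=K\rtimes Q,\qquad Q=\St_m(R/\fb'),$$
with $K$ polycyclic, and $Q$ lifts to $\St_m(S)$. The groups $H_p(Q;H_q(K))$ with $p\le2$ are finitely generated because $Q$ is finitely presented. The Hochschild--Serre spectral sequence shows that $H_3(K\rtimes Q)/H_3(Q)$ is finitely generated, as required.
\end{proof}

\begin{lemma}\label{layer}
The image of $Z\cap\hE(\fb')$ in $\hL/\hE(\fb)\Delta$ is polycyclic.
\end{lemma}

\begin{proof}
We compute in $\hL/\hE(\fb)\Delta$. Let $u\in\Omega$ be supported on at most three coordinates, and let $v(u)=0$ and $\rho\in\fa$. We claim that
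\begin{equation}\label{inSigma}
v(g)=0\quad\Longrightarrow\quad X(\rho s;u,v)\in\Sigma .
\end{equation}
If $v$ has a unit coordinate, this element is $Y(\rho u,v)$ by Proposition \ref{global}(4), since $\partial(g\wedge u)=su$. In general $v$ is the sum of such a covector and a multiple of $e_y^*$, where $y$ is outside the supports of $u$ and $g$. This proves the claim. Without the hypothesis on $v(g)$, the element $X(\rho s;u,v)$ still normalizes $\Sigma$, because its product with $X(-\rho v(g);u,\sigma)\in\Delta$ fixes $g$.

For a unit coordinate $z$ of $g$ put $v_z=e_z^*/e_z^*(g)$. Define a map $\theta$ from $\fa\Lambda^2V$ to the normalizer of $\Sigma$ modulo $\Sigma$ by
$$\theta(\rho\,e_a\wedge e_b)=X(\rho s;k_{ab},v_z),\qquad z\ne a,b .$$
By \eqref{inSigma} this is independent of $z$. One $z$ serves for any two pairs $(a,b)$, so the values commute and $\theta$ is a homomorphism. If $\eta\in\Lambda^2V$ is supported on three coordinates and $v(\partial\eta)=0$, then \eqref{inSigma} also gives
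\begin{equation}\label{theta}
X(\rho s;\partial\eta,v)\equiv\theta(\rho\,v(g)\,\eta)\pmod\Sigma .
\end{equation}
Taking $\eta=\partial e_J$ shows that $\theta$ kills $\fa\,\partial\Lambda^3V$, and taking $v=\sigma$ shows that it kills $s\fa\Lambda^2V$. It clearly kills $\fa\fb\Lambda^2V$. Thus $\theta$ is defined on
$$U=\fa\Lambda^2V\big/\fa(\partial\Lambda^3V+\fb'\Lambda^2V).$$

Every element of $\hE(\fb')$ is the product of an element of $\hE(\fb)$ and elements $X(\rho_is;\partial\eta_i,v_i)$ as in \eqref{theta}. Its class modulo $\Sigma$ is $\theta(\eta)$, where $\eta=\sum\rho_iv_i(g)\eta_i$. Its matrix is $1$ modulo $\fb'$, and it sends $g$ to $g+s\,\partial\eta$ modulo $\fb+s^2R$. If this matrix is $t(\omega,\sigma)$, then $I\omega\subset\fb'V$ and $\omega\equiv\partial\eta$ modulo $\fb'$. Hence $I\,\partial\eta\subset\fb'V$. The classes of such $\eta$ form a thin submodule of $U$. So the image of $Z\cap\hE(\fb')$ is finitely generated abelian modulo its intersection with $\Sigma$, and Lemma \ref{sigma} finishes the proof.
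\end{proof}

\begin{theorem}\label{kernel}
The kernel of $\hE\to E$ is polycyclic.
\end{theorem}

\begin{proof}
Since $\Delta\subset Z$, we have $Z\cap\hE(\fb_j)\Delta=(Z\cap\hE(\fb_j))\Delta$. These groups form a normal series from $\Delta$ to $Z\cap\hE$, with polycyclic factors by Lemma \ref{layer}. The kernel lies in $Z\cap\hE$, and it meets $\Delta$ in a finitely generated abelian group.
\end{proof}

\section{The quotient}

\begin{theorem}\label{quotient}
The group $G/E$ is polycyclic.
\end{theorem}

\begin{proof}
Let $E^+$ be the normal subgroup generated by $E$ and all $t(\omega,\sigma)$ with $\omega\in\Omega$. Then $E^+/E$ is a quotient of $\Omega/\fa\Omega$, so it suffices to consider $G/E^+$. Let $G_j$ consist of the elements of $G$ congruent to $1$ modulo $\fb_j$. Thus $G_0=1$ and $G_n=G$. Fix $j$, keep the notation of Section 7, and denote reduction modulo $\fb$ by a bar. We must show that $\bar G_j/(\bar G_j\cap\bar E^+)$ is polycyclic.

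For $\gamma\in\bar G_j$ write $\gamma g=g+s\omega$, so that $\sigma(\omega)=0$. The map $\gamma\mapsto\omega\bmod s$ is a homomorphism to the kernel of $\sigma$ on $V/\fb'V$. The elements $t(\rho sk_{ab},v_z)\in G_j\cap E$ map onto generators of the submodule $\fa\,\partial\Lambda^2V$, and the quotient by this submodule is thin. So we may pass to the subgroup on which $\omega=s\omega_1$.

On this subgroup, the class of $\omega_1$ in $\ker\bar\sigma/\partial\Lambda^2\bar V$ defines a homomorphism, because $s$ kills this thin module. We pass to its kernel. Now $\omega_1$ lifts to $\Omega$, and after multiplying by $t(-s\omega_1,\sigma)\in G_j\cap E^+$ we may assume that $\gamma g=g$.

An element of $\bar G$ fixing $g$ is determined by its action on $\bar V/\bar Rg$, since $\sigma(g)=s$ is not a zero divisor in $\bar R$. For $\gamma\in\bar G_j$ this action lies in the congruence subgroup $GL_m(\bar R,s\bar R)$. The images of the $Y(u,v)$ with $u\in\fa I(V/Rg)$ lie in $E$, fix $g$, and realize all of $E_m(\bar R,s\fa I\bar R)$. It remains to see that
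$$GL_m(\bar R,s\bar R)\big/E_m(\bar R,s\fa I\bar R)$$
is polycyclic. The units of $\bar R$ form a finitely generated group. By (S3) and the splitting of $\bar R\to\bar R/s\bar R$, the matrices of determinant $1$ form $E_m(\bar R,s\bar R)$. The quotient of this by $E_m(\bar R,s\fa I\bar R)$ is polycyclic, by Lemma \ref{nil} applied to the ideal $(s)$ of $\bar R/s\fa I\bar R$.
\end{proof}

\begin{theorem}\label{main}
Let $n\ge10^4$ and $k\ge1$. Every subgroup $\Gamma$ of $IA(M_n)$ that contains $\gamma_kIA(M_n)$ is finitely presented.
\end{theorem}

\begin{proof}
We first show that each $L_c$ is finitely presented. The group $L_c/E$ is polycyclic by Theorem \ref{quotient}, so the kernel of $\hL/\hE\to L_c/E$ is the normal closure of a finite set. By Theorem \ref{kernel}, the same is then true of the kernel of $\hL\to L_c$. Since $\hL$ is finitely presented, so is $L_c$. From now on we write $E_c$ for $E$.

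The ideal $I^{14}$ is generated by the products $\sigma(f_1)\cdots\sigma(f_{14})$ with $f_l\in\cG_l$. The commutator formula (b) of Section 4 holds in $G$ for all coefficients. It shows by induction that $t(k_A,w)\in\gamma_{i+1}G$ for $w\in I^{14i}A^\perp$. So $L_c\subset\Gamma$ for $c=14k$, and $\Gamma$ is finitely generated because $\Gamma/E_c$ is polycyclic.

The group $E_c$ contains all $t(k_A,w)$ with $w\in\fa IA^\perp$. Hence for large $c'$ we have
$$E_{c'}\subset L_{c'}\subset E_c\subset L_c\subset\Gamma .$$
Choose a finitely presented group $\hat\Gamma$ mapping onto $\Gamma$, with a homomorphism $i\colon L_c\to\hat\Gamma$ lifting the inclusion. For $\hat\gamma$ in a finite symmetric generating set of $\hat\Gamma$, with image $\gamma$, and $l$ in a finite generating set of $L_{c'}$, impose the relation
$$\hat\gamma\,i(l)\,\hat\gamma^{-1}=i(\gamma l\gamma^{-1}).$$
This makes sense because $E_c$ is normal. Now $i(E_{c'})$ is normal in $\hat\Gamma$ and maps isomorphically onto $E_{c'}$. So the kernel of $\hat\Gamma\to\Gamma$ maps isomorphically onto the kernel of $\hat\Gamma/i(E_{c'})\to\Gamma/E_{c'}$. Since $\Gamma/E_{c'}$ is polycyclic, this kernel is the normal closure of a finite set.
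\end{proof}

The kernel of $Aut(M_n)\to Aut(M_n/\gamma_{k+1}M_n)$ contains $\gamma_kIA(M_n)$, and finite presentability is preserved by extensions. So we obtain the following.

\begin{corollary}
Let $n\ge10^4$. Every term of the Andreadakis--Johnson filtration of $Aut(M_n)$ is finitely presented. So is every subgroup of $Aut(M_n)$ that contains one of these terms and has finitely presented image in $GL_n(\Z)$.
\end{corollary}

\end{document}
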